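# Pogorelov estimates for $\sigma_k$-curvature equations with Dini continuous, gradient-dependent data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the comparison Pogorelov estimate for admissible solutions of $\sigma_k(\kappa[u])=f(x,u,Du)$ for all $2\le k\le n$, assuming only that $f$ is positive and Dini continuous. The Dini condition is sharp. The previous estimate for general $k$ required $f\in C^{1,1}$, and $k\ge n/2$ when $f$ depends on $Du$. If $f$ only lies between two positive constants, we obtain a $C^{1,\alpha}$ estimate. The same argument bounds the curvature of closed star-shaped $k$-convex hypersurfaces with $\sigma_k(\kappa)=f(X,\nu)$ for every $k$, answering a question of Guan, Li and Li. The equation is never differentiated.

## 1. Introduction

Let $2\le k\le n$ and $\Gamma_k=\{\lambda\in\mathbb R^n:\sigma_1(\lambda),\dots,\sigma_k(\lambda)>0\}$. Let $\kappa[u]$ denote the principal curvatures of the graph of $u$, taken nonnegative for convex $u$. Let $\Omega\subset\mathbb R^n$ be bounded and open, and let $M,U\ge1$. We consider $u,w\in C^2(\Omega)\cap C(\overline\Omega)$ with
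$$
\rho:=w-u>0\ \text{ in }\Omega,\qquad \rho=0\ \text{ on }\partial\Omega,\qquad |u|,|w|\le U,\qquad |Du|,|Dw|\le M, \tag{1.1}
$$
$$
\kappa[u]\in\Gamma_k,\qquad \kappa[w]\in\overline\Gamma_k. \tag{1.2}
$$
A comparison Pogorelov estimate is a bound for $\rho^\beta|\kappa[u]|$ that does not depend on $D^2w$.

### Previous results

*Pogorelov estimates.* Chou and Wang [CW] proved such an estimate for $k$-Hessian equations. Sheng, Urbas and Wang [SUW] treated curvature equations with affine $w$. Qiu and Yan [QY] allowed a general admissible $w$ when $k=2$; see [HM] for curvature quotients. The best result for general $k$ that we know is due to Zhou [Z]. It assumes that $u\in C^4$, $f\in C^{1,1}$, and the largest principal curvature is everywhere simple. It covers $f(x,u)$ for $2\le k<n$, and $f(x,u,Du)$ for $n/2\le k<n$.

*Dependence on the normal.* Guan, Li and Li [GLL, Remark 3.5] asked whether $C^1$ bounds imply curvature bounds for closed $k$-convex hypersurfaces with $\sigma_k(\kappa)=f(X,\nu)$. For star-shaped hypersurfaces and $f\in C^2$, this is known for $k=2$ and for convex solutions [GRW], for $k=n-1$ and $k=n-2$ [RW1, RW2], and for $k\ge n/2$ by Yan [Yan]. Yang [Yang] independently treated $k>n/2$. We know of no general result for $3\le k<n/2$.

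*Rough data.* For the Monge–Ampère equation there are Caffarelli's $C^{2,\alpha}$ and $C^{1,\alpha}$ estimates [C1, C2], and estimates with Dini data [JW]. For $\sigma_2(D^2u)=f(x)$, Hölder data were treated by Chen–Zhou–Zhu and Dini data by Hung–Liu–Trudinger; see the account in [Ly]. For $\sigma_3(D^2u)=f(x)$ with Lipschitz $f$, see [CLZ]. For $\sigma_k(D^2u)=f(x)$, Lyu [Ly] bounds the Hessian under a square-root Dini condition and hypotheses that produce a comparison function; see also [JLZ]. For curvature equations with $k<n$, the results we know concern $k=2$ and Lipschitz data [CJZ, Li].

### New results

A *modulus* is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. It is *Dini* if $\int_0^1\omega(t)\,dt/t<\infty$.

**Theorem 1.** *Let $2\le k\le n$. Assume (1.1), (1.2) and*
$$\sigma_k(\kappa[u])=f(x,u,Du)\quad\text{in }\Omega.$$
*Suppose that, on $\{x\in\Omega,\ |z|\le U,\ |p|\le M\}$, the function $f(x,z,p)$ has a Dini modulus of continuity $\omega$ and satisfies $0<f_0\le f\le f_1$. Let $\Lambda\ge1$ satisfy $f(x,z,p)\le\Lambda f(x,z,p')$ there. Then*
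$$
\sup_\Omega\rho^\beta|\kappa[u]|\le C(n,k,M,U,f_0,f_1,\Lambda,\omega),\qquad \beta=528\,\Lambda M^2 .
$$

One may always take $\Lambda=f_1/f_0$, and one may take $\Lambda=1$ if $f=f(x,u)$. So Theorem 1 contains both main theorems of [Z]. It removes the restrictions on $k$ and the simplicity assumption, and it replaces $C^{1,1}$ by Dini continuity. Proposition 8.1 shows that the estimate fails for every modulus that is not Dini.

**Theorem 2.** *Assume (1.1), (1.2), and only that $0<f_0\le\sigma_k(\kappa[u])\le f_1$. For every $0<\alpha<f_0/f_1$ there is $C=C(n,k,M,U,f_0,f_1,\alpha)$ such that*
$$
|Du(x)-Du(y)|\le C\rho(x)^{-264M^2}|x-y|^\alpha\qquad(x,y\in\Omega).
$$

**Hessian equations.** *Theorems 1 and 2 also hold when $\kappa[u]$ and $\kappa[w]$ are replaced throughout by the eigenvalues of $D^2u$ and $D^2w$.*

For $f=f(x)$, the Hessian version of Theorem 1 overlaps with the works on rough data cited above. Its main new feature is gradient dependence for every $k$.

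**Theorem 3.** *Let $2\le k\le n$. Let $\Sigma\subset\mathbb R^{n+1}$ be a closed $C^2$ hypersurface, star-shaped about the origin, with outer normal $\nu$. Assume $|X|\le M$, $\langle X,\nu\rangle\ge1/M$, $\kappa\in\Gamma_k$ and $\sigma_k(\kappa)=f(X,\nu)$, where $0<f_0\le f\le f_1$ and $f$ has a Dini modulus $\omega$. Then*
$$\max_\Sigma|\kappa|\le C(n,k,M,f_0,f_1,\omega).$$

Corollary 8.2 gives a purely interior estimate for the scalar curvature equation with Dini data. All our results are a priori estimates for classical solutions. We do not claim that the exponents of $\rho$ are optimal.

### Method

For a point $P$ above the graph, let $R(P)^2$ be the least variance of a probability measure supported below the graph with barycentre $P$. An inequality $R^2\ge cH$, where $H$ is the height of $P$ above the graph, is a curvature bound. We prove it by touching $R$ from below with a barrier. At a touching point, Lemma 3.2 compares the Hessian of the barrier with the second fundamental forms at finitely many points of the graph. Lemma 2.2 extracts from this comparison a gain that exceeds the oscillation of $f$.

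Several ingredients have antecedents. The graph of $R$ is the dome of hyperbolic geometry [EM]. Lemma 3.2 is related to the convex envelope method [ALL] and to non-collapsing by inscribed balls [ALM]. The barrier profile is chosen in the spirit of [IL]. The two cases in Lemma 2.2 parallel those in [CW]. Our cutoff adapts the two-surface construction of [QY], also used in [Z].

## 2. Algebra

Write $F=\sigma_k^{1/k}$. For a symmetric bilinear form $B$, write $B[\xi]=B(\xi,\xi)$. For a covector $\ell$, write $\ell^2=\ell\otimes\ell$. Eigenvalues are listed in decreasing order, and $B\in\Gamma_k$ refers to the eigenvalues of $B$. The vector $(\lambda|j)$ is $\lambda$ with its $j$th entry deleted. We use the Newton–Maclaurin inequalities and the following standard facts [G, W].

**(G1)** The forms in $\Gamma_k$ make up an open convex cone, which is a component of $\{\sigma_k>0\}$. Its closure contains all nonnegative forms. If $A\in\Gamma_k$ and $B\in\overline\Gamma_k$, then $A+B\in\Gamma_k$ and $F(A+B)\ge F(A)+F(B)$.

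**(G2)** If $\lambda\in\Gamma_k$, then $(\lambda|j)\in\Gamma_{k-1}$, $|\lambda|\le n\lambda_1$, and
$$\min_j\sigma_{k-1}(\lambda|j)=\sigma_{k-1}(\lambda|1)\ge \frac{k\,\sigma_k(\lambda)}{n\lambda_1}.$$

Suppose $B$ has eigenvalues $\lambda$, and the unit vector $N$ has coordinates $N_j$ in an orthonormal eigenbasis. The cofactor formula gives, in any dimension,
$$
\sigma_l(B|_{N^\perp})=\sum_jN_j^2\,\sigma_l(\lambda|j). \tag{2.1}
$$
For $A\in\Gamma_k$ with eigenvalues $\lambda$, put
$$\mathcal E(A)=\min_{|e|=1}\sigma_{k-1}(A|_{e^\perp})=\sigma_{k-1}(\lambda|1).$$
Each $A|_{e^\perp}$ lies in $\Gamma_{k-1}$. Hence $\mathcal E^{1/(k-1)}$ is concave and nondecreasing on $\Gamma_k$. We have $\sigma_k(A+te\otimes e)=\sigma_k(A)+t\sigma_{k-1}(A|_{e^\perp})$. Adding rank-one forms one at a time therefore gives
$$
\sigma_k(A+E)\ge\sigma_k(A)+\mathcal E(A)\operatorname{tr}E\qquad(A\in\Gamma_k,\ E\ge0). \tag{2.2}
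$$

**Lemma 2.1.** *Let $\lambda\in\Gamma_k$, $\lambda_1\le1$, and $b=\max\{0,-\lambda_n\}$.*

*(a) We have $\sigma_{k-1}(\lambda|1)\ge b^k/(kn)$.*

*(b) Let $\mu=2b+C_1F(\lambda)$, with a suitable $C_1=C_1(n,k)>0$. Let $B$ be a form on an $(n+1)$-dimensional Euclidean space with eigenvalues $(1,\lambda)$. If $|N|=1$ and $\langle v,N\rangle=1$, then $B[v]+\mu|v|^2>0$ and*
$$
\sigma_k(B|_{N^\perp})\ge\frac{\sigma_k(\lambda)}{B[v]+\mu|v|^2}.
$$

*Proof.* (a) Assume $b>0$. Note that $b<n-1$, because $\sigma_1>0$. Put $s_j=\sigma_j(\lambda_2,\dots,\lambda_{n-1})$. For $1\le j\le k-1$ we have $\sigma_j(\lambda|1)=s_j-bs_{j-1}>0$. Hence $s_{k-2}>0$, $s_{k-1}\ge b^{k-1}$, and
$$\sigma_{k-1}(\lambda|n)=s_{k-1}+\lambda_1s_{k-2}\le ns_{k-1}/b.$$
Expanding in $\lambda_1,\lambda_n$ and using Newton's inequality, as in [Yang, §3], gives
$$
\sigma_{k-1}(\lambda|1)\,\sigma_{k-1}(\lambda|n)=s_{k-1}^2-s_ks_{k-2}+s_{k-2}\sigma_k(\lambda)\ge s_{k-1}^2/k .
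$$
These inequalities prove (a).

(b) Fix $j$ and let $z=\sigma_k(\lambda|j)/\sigma_{k-1}(\lambda|j)$, so that $\sigma_k(\lambda)=\sigma_{k-1}(\lambda|j)(\lambda_j+z)$. If $z>2b$, then $(\lambda|j)\in\Gamma_k$. Maclaurin's inequality then gives $\sigma_{k-1}(\lambda|j)\ge c(n,k)z^{k-1}$, so $\sigma_k(\lambda)\ge c(n,k)z^k/2$. Thus $z\le\mu$ in every case, for suitable $C_1$. Consequently
$$\sigma_{k-1}(\lambda|j)\ge\frac{\sigma_k(\lambda)}{\lambda_j+\mu},\qquad \lambda_j+\mu>0.$$
Put $\lambda_0=1$. By (2.1),
$$
\sigma_k(B|_{N^\perp})=\sigma_k(\lambda)+\sum_{j=1}^nN_j^2(1-\lambda_j)\sigma_{k-1}(\lambda|j)
\ge\sigma_k(\lambda)\sum_{j=0}^nN_j^2\frac{1+\mu}{\lambda_j+\mu}.
$$
Finally, Cauchy–Schwarz gives $1=\langle v,N\rangle^2\le(B[v]+\mu|v|^2)\sum_{j=0}^nN_j^2/(\lambda_j+\mu)$. ∎

From now on, the $t_i$ are finitely many positive weights with sum $1$.

**Lemma 2.2.** *Let $L\ge1$ and $0<\eta<1$. There are $c_0(n,k,L)$ and $c_1(n,k,L,\eta)$ in $(0,1)$ with the following property.*

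*Let $m$ be a covector on $\mathbb R^{n+1}$ and let $g=|\cdot|^2+m^2$. Let $B_i$ have $g$-eigenvalues $(1,\lambda^i)$, where $\lambda^i\in\Gamma_k$ and $\lambda_1^i\le1$. Let $B\ge\sum t_iB_i$. Let $\mathcal T$ be a hyperplane and $\ell=m|_{\mathcal T}$. Suppose that $a\in(0,1)$ and $v_0\in\mathbb R^{n+1}$ satisfy*
$$
m(v_0)=1,\qquad B[v_0]=a,\qquad B(v_0,\cdot)|_{\mathcal T}=-\ell, \tag{2.3}
$$
$$
|v_0|^2\le L(1-a),\qquad|\ell|^2\le c_1(1-a).
$$
*Then $Q=B|_{\mathcal T}+\frac12\ell^2$ lies in $\Gamma_k$ with respect to the Euclidean metric, and:*

*(i) $F(Q)\ge(1+c_0(1-a))\sum t_iF(\lambda^i)$;*

*(ii) if $F(\lambda^i)\le c_1$ for all $i$, then $\sigma_k(Q)\ge(a+\eta)^{-1}\min_i\sigma_k(\lambda^i)$.*

*Proof.* Eigenvalues and traces of all forms other than $Q$ are taken with respect to $g$.

*Step 1: normalization.* Write $v_0=cN+v_0'$, where $N$ is a $g$-unit normal to $\mathcal T$, $c\ge0$, and $v_0'\in\mathcal T$. For $\xi\in\mathcal T$ we have $g(v_0,\xi)=\langle v_0,\xi\rangle+\ell(\xi)$. Hence
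$$|v_0'|_g\le|v_0|+|\ell|\le2\sqrt{L(1-a)},\qquad |\ell(v_0')|\le2\sqrt{Lc_1}\,(1-a).$$
Since $1=c\,m(N)+\ell(v_0')$ and $|m(N)|\le1$, we get $c\ge1-2\sqrt{Lc_1}(1-a)$.

Put $v=v_0/c=N+v'$. Then $B[v]=a/c^2$ and $B(v,N)=(a+\ell(v_0'))/c^2$. For small $c_1$,
$$
|v'|_g^2\le5L(1-a),\qquad \max\{B[v],B(v,N)\}\le a+\tfrac\eta2(1-a). \tag{2.4}
$$

*Step 2: a gain in the trace.* By Cauchy interlacing, $B_i|_{\mathcal T}=A_i'+E_i$, where $A_i'$ has eigenvalues $\lambda^i$ and $E_i\ge0$. Taking traces gives $\operatorname{tr}E_i=1-B_i[N]$. Put
$$\bar A=\sum t_iA_i',\qquad D=g-\sum t_iB_i,\qquad\Delta=B-\sum t_iB_i.$$
Then $\bar A\in\Gamma_k$, $\bar A\le g$, $0\le D\le ng$ and $\Delta\ge0$. Also $B|_{\mathcal T}=\bar A+E$, where $E\ge0$ and
$$T:=\operatorname{tr}E=D[N]+\operatorname{tr}(\Delta|_{\mathcal T}).$$
We have $\Delta(v,N)=\Delta[N+v'/2]-\Delta[v']/4\ge-|v'|_g^2T/4$. Cauchy–Schwarz for $D$ gives $D(v,N)\le T+|v'|_g\sqrt{nT}$. Therefore
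$$
\frac{1-a}2\le1-B(v,N)=D(v,N)-\Delta(v,N)\le\Big(1+\frac{5L}4\Big)T+\sqrt{5nL(1-a)T}.
$$
It follows that $T\ge c_2(1-a)$ for some $c_2=c_2(n,L)\in(0,1)$.

*Step 3: change of metric.* Suppose a form $S\le B|_{\mathcal T}$ has $g$-eigenvalues $\nu_j$. On some $j$-dimensional subspace, $S\ge\nu_jg$. On that subspace,
$$
Q\ge\nu_j|\cdot|^2+(\nu_j+\tfrac12)\ell^2. \tag{2.5}
$$
By the min–max principle, this bounds the $j$th Euclidean eigenvalue of $Q$ from below.

Let $b_i,\mu_i$ be the numbers associated with $\lambda^i$ in Lemma 2.1. Put $b_0=\eta/(48L)$ and $\underline\sigma=\min_i\sigma_k(\lambda^i)$. In each of two cases we prove $Q\in\Gamma_k$, statement (ii), and
$$
\sigma_k(Q)\ge\sigma_k(\bar A)+\tfrac12c_2(1-a)\mathcal E(\bar A). \tag{2.6}
$$
Statement (i) follows from (2.6), since $\mathcal E(\bar A)\ge\frac kn\sigma_k(\bar A)$ and $F(\bar A)\ge\sum t_iF(\lambda^i)$.

*Case 1: $\sum t_ib_i\le b_0$.* Here $B|_{\mathcal T}\ge\bar A\ge-g/2$. By (2.5), the eigenvalues of $Q$ dominate those of $B|_{\mathcal T}$. So $Q\in\Gamma_k$, and (2.2) gives (2.6).

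For (ii), take $C_1c_1\le2b_0$. Then $|v|_g^2\sum t_i\mu_i\le6L\cdot4b_0=\eta/2$. By (G1), Lemma 2.1(b), Jensen's inequality and (2.4),
$$
F(Q)\ge\sum t_iF(B_i|_{\mathcal T})\ge\underline\sigma^{1/k}\sum t_i\big(B_i[v]+\mu_i|v|_g^2\big)^{-1/k}\ge\underline\sigma^{1/k}(a+\eta)^{-1/k}.
$$

*Case 2: $\sum t_ib_i>b_0$.* Lemma 2.1(a), concavity of $\mathcal E^{1/(k-1)}$ and Jensen's inequality give
$$\mathcal E(\bar A)\ge e_0:=b_0^k/(kn).$$
Take $S=\bar A+c_2(1-a)E/T$. Its eigenvalues $\nu_j$ lie in $[-n,2]$. By (2.5), the eigenvalues of $Q$ are at least $\nu_j-n|\ell|^2$. For $0\le t\le n|\ell|^2$, (2.2) gives
$$
\sigma_k(\nu_1-t,\dots,\nu_n-t)\ge\sigma_k(\bar A)+c_2(1-a)\mathcal E(\bar A)-C(n,k)c_1(1-a).
$$
Choose $c_1$ with $C(n,k)c_1\le c_2e_0/2$. Then the whole segment stays in $\Gamma_k$. So $Q\in\Gamma_k$ and (2.6) holds.

For (ii), require also $c_1^k\le c_2e_0\eta/2$. Then (2.6) gives
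$$\sigma_k(Q)\ge\underline\sigma\Big(1+\frac{1-a}{\eta}\Big)\ge\frac{\underline\sigma}{a+\eta}.\qquad ∎$$

## 3. The least variance function

For a closed set $\mathcal C\subset\mathbb R^{n+1}$, define $R:\mathbb R^{n+1}\to[0,\infty]$ by
$$
R(P)^2=\inf\Big\{\sum t_i|X_i-P|^2:\ X_i\in\mathcal C,\ \sum t_iX_i=P\Big\}.
$$

**Lemma 3.1.** *$R$ is lower semicontinuous, and the infimum is attained when it is finite.*

*Proof.* By Carathéodory's theorem applied to the points $(X,|X|^2)$, it suffices to use $n+3$ points. Consider representations of points $P_j\to P$ with bounded variances. Then $\sum t_i|X_i|^2$ is bounded. Along a subsequence the weights converge, and each $X_i$ either converges or tends to infinity. In the latter case $t_i\to0$ and $t_iX_i\to0$. Discarding these points leaves, in the limit, a representation of $P$ whose variance is at most the lower limit of the variances. Both claims follow. ∎

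**Lemma 3.2.** *Let $P\notin\mathcal C$. Let $G$ be $C^2$ near $P$, with $0<G\le R$ and $G(P)=R(P)$. Let $(t_i,X_i)$ attain $R(P)$. Evaluating at $P$, set*
$$O=P+G\nabla G,\qquad r^2=R^2+|O-P|^2,\qquad g=|\cdot|^2+dG^2 .$$

*(a) The open ball $\mathbb B_r(O)$ misses $\mathcal C$, and every $X_i$ lies on its boundary.*

*(b) Suppose that $\mathcal C$ is bounded by a $C^2$ hypersurface near each $X_i$. Let $A_i$ be its second fundamental form with respect to $N_i=(O-X_i)/r$. Then $rA_i\le|\cdot|^2$, and*
$$-G\,D^2G\ge\sum t_iB_i\quad\text{at }P,$$
*where the $g$-eigenvalues of $B_i$ are $1$ and the eigenvalues of $rA_i$.*

*Proof.* (a) The function $\Psi=R^2+|\cdot|^2=\inf\sum t_i|X_i|^2$ is convex. It is touched from below at $P$ by $G^2+|\cdot|^2$, so $2O$ is a subgradient there. For $X\in\mathcal C$ this gives
$$|X|^2=\Psi(X)\ge\Psi(P)+2\langle O,X-P\rangle,$$
which says $|X-O|\ge r$. Since $\sum t_i|X_i-O|^2=R^2+|P-O|^2=r^2$, equality holds for every $X_i$.

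(b) By (a), $N_i$ is normal to the hypersurface and $rA_i\le|\cdot|^2$. Put $Y_i=X_i-P$. Expanding $|P-O|^2=|X_i-O-Y_i|^2$ gives
$$2\langle Y_i,X_i-O\rangle=|Y_i|^2+R^2>0.$$
For $\xi\in\mathbb R^{n+1}$ define
$$
\psi_i(\xi)=\frac{\langle\xi,X_i-O\rangle}{\langle Y_i,X_i-O\rangle}
=\frac{2\langle\xi,Y_i\rangle-2R\,dG(\xi)}{|Y_i|^2+R^2},\qquad T_i\xi=\xi-\psi_i(\xi)Y_i .
$$
Then $T_i\xi\perp N_i$. Substituting for $2\langle\xi,Y_i\rangle$ gives $|T_i\xi|^2=|\xi|^2-R^2\psi_i^2-2R\psi_i\,dG(\xi)$. Thus
$$
g[\xi]=|T_i\xi|^2+m_i(\xi)^2,\qquad m_i:=R\psi_i+dG. \tag{3.1}
$$
So $\xi\mapsto(T_i\xi,m_i(\xi))$ is an isometry from $(\mathbb R^{n+1},g)$ onto $N_i^\perp\oplus\mathbb R$. Hence the form
$$B_i[\xi]=rA_i[T_i\xi]+m_i(\xi)^2$$
has the stated eigenvalues.

Fix $\xi$. Choose $C^2$ curves $X_i(s)$ in $\partial\mathcal C$ with $X_i(0)=X_i$ and $X_i'(0)=T_i\xi$. Set
$$t_i(s)=t_i\Big(1+s\psi_i(\xi)-s\sum_jt_j\psi_j(\xi)\Big),\qquad P(s)=\sum t_i(s)X_i(s).$$
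For small $s$ these weights are positive and sum to $1$. Since $\sum t_iY_i=0$, we have $P'(0)=\xi$. From $G\le R$,
$$
\begin{aligned}
G(P(s))^2+|P(s)-O|^2&\le\sum t_i(s)|X_i(s)-O|^2\\
&=r^2+s^2\sum t_i\big(|T_i\xi|^2-rA_i[T_i\xi]\big)+o(s^2).
\end{aligned}
$$
The function $G^2+|\cdot-O|^2$ has a critical point at $P$. So the left side equals $r^2+s^2(GD^2G[\xi]+g[\xi])+o(s^2)$. Comparing the coefficients of $s^2$ and using (3.1) proves (b). ∎

## 4. A criterion against touching, and the barrier profile

**Proposition 4.1.** *Given $L,\Lambda\ge1$ and $0<\alpha<1/\Lambda$, there are $K\ge1$ and $\delta_1>0$, depending only on $n,k,L,\Lambda,\alpha$, with the following property.*

*In the situation of Lemma 3.2(b), suppose that all $A_i\in\Gamma_k$. Let $A\in\Gamma_k$ be a form on a hyperplane $\mathcal T$. Put $B=-GD^2G$, $m=dG$ and $\ell=m|_{\mathcal T}$. Then there are no $v_0$, $a\in[\alpha,1)$ and $\delta\in(0,\delta_1]$ satisfying (2.3) and all of the following:*

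- **(T1)** $|v_0|^2\le L(1-a)$, $\ |\ell|^2\le L\delta(1-a)$, *and* $rF(A_i)\le L\delta$ *for all* $i$;
- **(T2)** $(1+L\delta(1-a))\,rA-\big(B|_{\mathcal T}+\frac12\ell^2\big)\in\overline\Gamma_k$;
- **(T3)** $\sigma_k(A)\le\Lambda\sigma_k(A_i)$ *for all* $i$;
- **(T4)** *either* $a=\alpha$, *or* $\sum t_i\log\big(F(A)/F(A_i)\big)\le L(1-a)/K$.

*Proof.* Take $c_0,c_1$ from Lemma 2.2 with $\eta=(1/\Lambda-\alpha)/2$. Put $K=8L/c_0$ and require $L\delta_1\le\min\{c_1,c_0/8\}$. Suppose all the conditions hold. Lemma 2.2 applies, with $\lambda^i$ the eigenvalues of $rA_i$. By (T2) and (G1),
$$F(Q)\le(1+L\delta(1-a))\,rF(A).$$

If $a=\alpha$, then Lemma 2.2(ii) and (T3) give $1\le\Lambda(\alpha+\eta)(1+L\delta)^k$. This is false for small $\delta_1$, because $\Lambda(\alpha+\eta)<1$.

Otherwise, Lemma 2.2(i), the arithmetic–geometric mean inequality and (T4) give
$$
\tfrac12c_0(1-a)\le\log(1+c_0(1-a))\le(L\delta+L/K)(1-a)\le\tfrac14c_0(1-a).
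$$
This is also false. ∎

Call $\varpi:[0,\infty)\to(0,\infty)$ a *majorant* if it is continuous, concave and nondecreasing, with $\varpi(t)\ge t$. In particular $\varpi(0)>0$, and $\varpi(Ct)\le C\varpi(t)$ for $C\ge1$.

Given a majorant, $\alpha\in(0,1)$ and $K\ge1$, define
$$
\gamma=\frac{\alpha}{1+\alpha},\qquad a(\zeta)=\max\{\alpha,\,1-K\varpi(\zeta^\gamma)\},\qquad q(\zeta)=\frac1{1+a(\zeta)},
$$
$$
\phi(\zeta)=\exp\int_1^\zeta q(t)\frac{dt}t,\qquad\Phi(s,H)=s\,\phi(H/s)\qquad(s,H>0).
$$
The function $q$ is nondecreasing, with $\frac12<q(0)\le q\le1-\gamma$. It equals $1-\gamma$ for $\zeta\ge1$. We need four properties of $\Phi$.

**(P1)** $\Phi$ is increasing in both variables, and $\Phi=s^\gamma H^{1-\gamma}$ for $H\ge s$. For fixed $s$, $\Phi(s,H)=o(\sqrt H)$ as $H\to0$. This follows from the bounds on $q$.

**(P2)** With $q=q(H/s)$, for all $s',H'>0$,
$$\Phi(s',H')\ge\Phi(s,H)\,(s'/s)^{1-q}(H'/H)^q.$$
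This holds because $\log\phi$ is a convex function of $\log\zeta$.

**(P3)** Put $\theta=H/\Phi(s,H)$ and $a=a(H/s)$. Then $\theta\le(H/s)^\gamma$. Consequently, either $a=\alpha$ or $1-a\ge K\varpi(\theta)$. If also $\theta\le2M$, then
$$\Phi(s,H)+H\le Cs\theta,\qquad\theta\le C(1-a),\qquad C=C(M,\alpha).$$

To check this, let $\zeta=H/s$, so that $\theta=\zeta/\phi(\zeta)$. For $\zeta\le1$ we have $\zeta^{1-\gamma}\le\phi\le\sqrt\zeta$, and hence $\phi\le\theta\le\zeta^\gamma$. For $\zeta\ge1$ we have $\theta=\zeta^\gamma\ge1$, and $\theta\le 2M$ gives $\phi\le\zeta\le(2M)^{1/\gamma}$. The bound $\theta\le C(1-a)$ is immediate if $a=\alpha$, and otherwise follows from $\varpi(\theta)\ge\theta$.

**(P4)** For $H\le s$,
$$
\Phi(s,H)^2\ge sH\exp\Big(-\frac K\gamma\int_{(H/s)^\gamma}^1\varpi(t)\frac{dt}t\Big).
$$
This follows from $2q-1\le1-a\le K\varpi(\zeta^\gamma)$.

## 5. The main estimate

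To cover Hessian equations as well, we work with the graph of $\varepsilon u$, where $0<\varepsilon\le1$. For curvature equations one may take $\varepsilon=1$ throughout. Write $d_\Omega(x)=\operatorname{dist}(x,\partial\Omega)$. By (1.1), $\rho\le2Md_\Omega$.

**Proposition 5.1.** *Assume (1.1), $\kappa[\varepsilon u]\in\Gamma_k$ and $\kappa[\varepsilon w]\in\overline\Gamma_k$. Assume also that $u$ is $C^2$ in a neighbourhood of $\overline\Omega$. Let $\varpi$ be a majorant, $r_0>0$ and $\Lambda\ge1$. Suppose that $\mathsf f=\varepsilon^{-k}\sigma_k(\kappa[\varepsilon u])$ satisfies $\mathsf f\le f_1$ and*
$$
\log\frac{\mathsf f(x)}{\mathsf f(y)}\le\min\big\{\log\Lambda,\ \varpi\big(|x-y|+|Du(x)-Du(y)|\big)\big\} \tag{5.1}
$$
*whenever $x\in\Omega$ and $|x-y|<\min\{r_0,d_\Omega(x)\}$. Let $0<\alpha<1/\Lambda$ and $\beta\ge132M^2/\gamma$.*

*Then there are $K\ge1$ and $\delta_0>0$, depending only on $n,k,M,U,f_1,r_0,\Lambda,\alpha,\beta$, such that*
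$$
\Phi\big(\delta_0\rho(x)^\beta,H\big)\le2M|h| \tag{5.2}
$$
*whenever $x\in\Omega$, $|h|<d_\Omega(x)$ and $H=\frac12\big(u(x+h)+u(x-h)\big)-u(x)>0$.*

*Proof.* The constants $C$ and the smallness conditions on $\delta_0$ below depend only on the listed data. They do not depend on $K$, $\varpi$ or $\varepsilon$. We fix $K$ at the end.

**Step 1: the cutoff.** For $x\in\Omega$ put
$$
\tau(x)=\max_{|y-x|\le\rho(x)/(2M)}\Big\{(w(y)-u(x))^2-16M^2|y-x|^2\Big\}.
$$
This ball lies in $\overline\Omega$, and on it $\frac12\rho(x)\le w(y)-u(x)\le\frac32\rho(x)$. So $\tau$ is continuous and $\rho^2\le\tau\le\frac94\rho^2$. The expression in braces is negative on the boundary sphere, so every maximizer is interior.

Fix $x$ and a maximizer $y$. Put $b=w(y)-u(x)$, $p=Du(x)$ and $p'=Dw(y)$. Then
$$bp'=16M^2(y-x),\qquad b^2\ge\tau(x).$$
Let $N,N'$ be the upward unit normals of the graph of $\varepsilon u$ at $x$ and of the graph of $\varepsilon w$ at $y$. Let $\mathcal T=N^\perp$. We identify $\xi\in\mathbb R^n$ with $\hat\xi=(\xi,\varepsilon p\cdot\xi)\in\mathcal T$.

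Reflection in the hyperplane $(N+N')^\perp$ maps $\mathcal T$ isometrically onto $N'^\perp$. It moves $\hat\xi$ by the distance $2|\langle\hat\xi,N'\rangle|/|N+N'|$. Let $J\xi$ be the horizontal part of the image of $\hat\xi$. We have $\langle\hat\xi,N'\rangle=\varepsilon N'_{n+1}(p-p')\cdot\xi$ and $|N+N'|\ge N'_{n+1}$. Hence
$$|J\xi-\xi|\le2|(p'-p)\cdot\xi|.$$
Since the reflection is an isometry, the form $S[\xi]=D^2w(y)[J\xi]$ on $\mathcal T$ lies in $\overline\Gamma_k$.

The function
$$\tilde\tau(x+\xi)=\big(w(y+J\xi)-u(x+\xi)\big)^2-16M^2|y-x+J\xi-\xi|^2$$
touches $\tau$ from below at $x$. At that point $d\tilde\tau(\xi)=2b(p'-p)\cdot\xi$, and
$$
D^2\tilde\tau[\xi]\ge2b(S-D^2u)[\xi]-32M^2|J\xi-\xi|^2\ge2b(S-D^2u)[\xi]-32M^2\frac{d\tilde\tau(\xi)^2}{\tau}.
$$
So $\chi=\log\tilde\tau$ satisfies, at $x$,
$$
|D\chi|\le\frac{6M}\rho,\qquad D^2\chi\ge\frac{2b}\tau(S-D^2u)-33M^2d\chi^2,\qquad0<\frac{2b}\tau\le\frac3\rho. \tag{5.3}
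$$

**Step 2: a touching point.** Let $\tilde u=u$ on $\overline\Omega$ and $\tilde u=-U$ elsewhere. The set $\mathcal C=\{(y,z):z\le\varepsilon\tilde u(y)\}$ is closed. For $x\in\Omega$ and $H>0$, write $R(x,H)$ for the value of $R$ at
$$P=(x,\varepsilon(u(x)+H)).$$
If $P=\sum t_iX_i$ with $X_i=(x_i,z_i)\in\mathcal C$, then $\sum t_ix_i=x$ and $H\le\sum t_i\tilde u(x_i)-u(x)$. Therefore, when $R=R(x,H)$ is finite,
$$
H\le2U,\qquad H\le MR+\frac{2UR^2}{d_\Omega(x)^2},\qquad H\le K_uR^2. \tag{5.4}
$$
The second bound uses $\tilde u(y)-u(x)\le M|y-x|+2U|y-x|^2/d_\Omega(x)^2$. The third uses
$$\tilde u(y)\le u(x)+Du(x)\cdot(y-x)+K_u|y-x|^2\qquad(x\in\Omega,\ y\in\mathbb R^n).$$
Such a $K_u$ exists because $u$ is $C^2$ near $\overline\Omega$. It is used only for compactness.

We claim that
$$
R(x,H)>\Phi\big(\delta_0\tau(x)^{\beta/2},H\big)\qquad(x\in\Omega,\ H>0). \tag{5.5}
$$
This implies (5.2). Indeed, the two graph points over $x\pm h$, with equal weights, give $R(x,H)\le2M|h|$, and $\tau\ge\rho^2$.

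Suppose (5.5) fails. Consider the nonempty set of triples $(x,H,\delta)$ with $0<\delta\le\delta_0$ and $R(x,H)\le\Phi(\delta\tau(x)^{\beta/2},H)$. On this set $H\le2U$ and $\sqrt{H/K_u}\le\Phi$. By (P1), first $H$ and then $\delta\tau(x)^{\beta/2}$ are bounded below by positive constants. By Lemma 3.1 the set is compact.

Choose a triple $(x,H,\delta)$ with least $\delta$. Then $R\ge\Phi(\delta\tau^{\beta/2},\cdot)$ on $\Omega\times(0,\infty)$, with equality at $(x,H)$. From now on all quantities are evaluated at this point. Put
$$s=\delta\tau^{\beta/2},\qquad\theta=H/R,\qquad a=a(H/s),\qquad q=\frac1{1+a},\qquad\mu=\frac{\beta(1-q)}2\ge66M^2.$$
Let $\mathsf H(y,z)=z/\varepsilon-u(y)$. By (P2) and Step 1, for a suitable constant $c>0$ the function
$$G(y,z)=c\,e^{\mu\chi(y)}\,\mathsf H(y,z)^q$$
touches $R$ from below at $P$. Let $O$, $r$, $t_i$, $X_i=(x_i,z_i)$ and $N_i$ be as in Lemma 3.2.

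**Step 3: size estimates.** We first show that $\theta\le2M$. If $H\le s$, then $\theta\le1$ by (P3). If $H>s$, then, since $\gamma<1/2$ and $\beta\gamma\ge1$,
$$R^2/H=s^{2\gamma}H^{1-2\gamma}\le C\delta^{2\gamma}d_\Omega(x)^2.$$
For small $\delta_0$, (5.4) then gives $H\le MR+H/2$, as required.

Since $s\le C\delta\rho^2$, (P3) now yields
$$
R+H\le Cs\theta\le C\delta\theta\rho,\qquad\theta\le C(1-a). \tag{5.6}
$$

Let $W=\sqrt{1+\varepsilon^2|Du(x)|^2}$. Since $\nabla\mathsf H=(W/\varepsilon)N$,
$$
O-P=r_*N+\mu R^2\nabla\chi,\qquad r_*=\frac{qWR}{\varepsilon\theta}.
$$
We have $R\le2\varepsilon\theta r_*$. By (5.3) and (5.6), $|O-P-r_*N|\le C\varepsilon\delta\theta r_*$. Hence, for small $\delta_0$,
$$
r\ge(1-C\delta\theta)r_*\ge\tfrac12r_*,\qquad|r-r_*|\le C\varepsilon\theta r_*,\qquad\varepsilon r\le Cs. \tag{5.7}
$$

The ball $\mathbb B_r(O)$ misses the half-space $\{z\le-\varepsilon U\}\subset\mathcal C$. So every point $(y,z)$ of its closure satisfies $|y-O'|^2\le2r(z+\varepsilon U)$, where $O'$ is the horizontal part of $O$. The points $X_i$ and $P$ have height at most $\varepsilon U$. Therefore, for small $\delta_0$,
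$$
|x_i-x|\le4\sqrt{U\varepsilon r}\le C\sqrt\delta\,\rho<\min\{r_0,d_\Omega(x)\}. \tag{5.8}
$$
Thus each $X_i$ lies on the graph of $\varepsilon u$ over $\Omega$, and $N_i$ is its upward normal. Lemma 3.2(b) applies, with $A_i\in\Gamma_k$ and $\sigma_k(A_i)=\varepsilon^k\mathsf f(x_i)$.

Next,
$$r|N_i-N|\le|X_i-P|+|O-P-r_*N|+|r-r_*|,\qquad \sum t_i|X_i-P|\le R.$$
Hence $\sum t_i|N_i-N|\le C\varepsilon\theta$. The slope $\varepsilon Du$ is a Lipschitz function of the normal, with constant $C(M)$. So
$$
\sum t_i\big(|x_i-x|+|Du(x_i)-Du(x)|\big)\le C\theta. \tag{5.9}
$$

**Step 4: the conditions of Proposition 4.1.** Take $\mathcal T=N^\perp=\ker d\mathsf H$. Let $A=(\varepsilon/W)D^2u(x)$, which is the second fundamental form at $x$. Let $v_0=(\varepsilon\theta/q)e_{n+1}$.

Near $P$ we have $\partial_{v_0}G=\theta G/\mathsf H$, with $\theta$ held fixed. So at $P$,
$$dG(v_0)=1,\qquad B(v_0,\cdot)=-dG+\theta^{-1}d\mathsf H.$$
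This gives $B[v_0]=1/q-1=a$ and $B(v_0,\cdot)|_{\mathcal T}=-\ell$. Thus (2.3) holds.

We have $|v_0|\le2\theta$. Also $\ell=\mu R\,d\chi|_{\mathcal T}$, so $|\ell|\le C\delta\theta$. By (5.7), $rF(A_i)\le\varepsilon rf_1^{1/k}\le C\delta$. Together with (5.6), these bounds give (T1).

For (T2), write $B=-R^2D^2\log G-dG^2$. On $\mathcal T$ we have $D^2\log G=\mu D^2\chi-(q/H)D^2u$. By (5.3),
$$
B|_{\mathcal T}\le R^2\Big(\frac qH+\frac{2\mu b}\tau\Big)D^2u-\frac{2\mu bR^2}\tau S+\Big(\frac{33M^2}\mu-1\Big)\ell^2 .
$$
The last coefficient is at most $-\frac12$. The first term equals $r'A$, where by (5.3), (5.6) and (5.7),
$$
r'=r_*\Big(1+\frac{2\mu bH}{q\tau}\Big)\le(1+C\delta(1-a))\,r .
$$
Since $A$, $S$ and all nonnegative forms lie in the convex cone $\overline\Gamma_k$, (T2) follows.

Condition (T3) follows from (5.1) and (5.8). If $a\ne\alpha$, then (5.1), concavity of $\varpi$, (5.9) and (P3) give
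$$
\sum t_i\log\frac{F(A)}{F(A_i)}\le\varpi(C\theta)\le C\varpi(\theta)\le\frac{C(1-a)}K.
$$
This is (T4).

All conditions therefore hold with a constant $L$ that depends only on the listed data, and not on $K$. Take $K$ and $\delta_1$ from Proposition 4.1 for this $L$, and require $\delta_0\le\delta_1$. We reach a contradiction, which proves (5.5). ∎

## 6. Proofs of Theorems 1 and 2

We treat curvature and Hessian equations together. For small $\eta>0$ put
$$
w_\eta=w-\eta\quad\text{(curvature case)},\qquad w_\eta=(1-\eta)w+\eta u-\eta\quad\text{(Hessian case)}.
$$
The sets $\Omega_\eta=\{w_\eta>u\}$ are compactly contained in $\Omega$ and exhaust it as $\eta\to0$. The pair $(u,w_\eta)$ satisfies (1.1) on $\Omega_\eta$.

In the curvature case take $\varepsilon=1$. In the Hessian case, $D^2w_\eta\in\Gamma_k$ by (G1). As $\varepsilon\to0$, the vectors $\varepsilon^{-1}\kappa[\varepsilon u]$ and $\varepsilon^{-1}\kappa[\varepsilon w_\eta]$ converge uniformly on $\overline\Omega_\eta$ to the eigenvalues of $D^2u$ and $D^2w_\eta$. We choose $\varepsilon$ so small that both graphs are admissible there and
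$$|\log\mathsf f-\log\sigma_k(D^2u)|\le\eta/2.$$
In both cases $\mathsf f\le2f_1$.

**Proof of Theorem 1.** Write $\tilde f(x)=f(x,u(x),Du(x))$. For $|x-y|<d_\Omega(x)$ we have $|u(x)-u(y)|\le M|x-y|$, and therefore
$$\log\frac{\tilde f(x)}{\tilde f(y)}\le C\omega\big(|x-y|+|Du(x)-Du(y)|\big).$$
Choose $r_0$ with $\omega(2Mr_0)\le f_0/2$. If also $|x-y|<r_0$, then
$$\tilde f(x)\le\Lambda f(x,u(x),Du(y))\le\tfrac32\Lambda\tilde f(y).$$
So for small $\eta$, (5.1) holds on $\Omega_\eta$ with $2\Lambda$ in place of $\Lambda$ and with
$$\varpi(t)=C\omega(t)+t+\eta.$$
Take $\alpha=1/(3\Lambda)$. Then $\gamma\ge1/(4\Lambda)$, so $\beta=528\Lambda M^2$ is allowed in Proposition 5.1. The constants $K$ and $\delta_0$ do not depend on $\eta$.

Fix $x\in\Omega$, and fix $h$ so small that $|h|<d_\Omega(x)$ and $M|h|<\delta_0\rho(x)^\beta$. If the number $H$ in (5.2) is positive, apply (5.2) and (P4), and let $\eta\to0$. The lower limit of the integral in (P4) stays away from zero, so the contribution of $\eta$ vanishes. The rest of the integral is bounded by the Dini condition. We obtain
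$$
u(x+h)+u(x-h)-2u(x)\le C\rho(x)^{-\beta}|h|^2,
$$
and this is trivial if $H\le0$. Letting $h\to0$ gives $D^2u(x)\le C\rho(x)^{-\beta}I$. This bounds the largest eigenvalue of $D^2u$ and the largest principal curvature. By (G2), the others are bounded too. ∎

**Proof of Theorem 2.** Choose $\Lambda$ with $f_1/f_0<\Lambda<1/\alpha$. Take $r_0=1$, $\beta=264M^2/\alpha$ and $\varpi(t)=t+1+\log\Lambda$. Then (5.1) holds on $\Omega_\eta$ for small $\eta$. Here $a\equiv\alpha$ and $\Phi=s^\gamma H^{1-\gamma}$. Letting $\eta\to0$ in (5.2) gives
$$
u(x+h)+u(x-h)-2u(x)\le C\rho(x)^{-264M^2}|h|^{1+\alpha}\qquad(|h|<d_\Omega(x)). \tag{6.1}
$$
We pass from this one-sided bound to a two-sided one by a standard argument; compare [BFM].

Fix $x$. Put $\Theta=\rho(x)^{-264M^2}$ and $\mathcal B=\mathbb B_{\rho(x)/(8M)}(x)$. On $\mathcal B$ we have $\rho\ge\frac34\rho(x)$. For $y,y+h\in\mathcal B$ and $0<t\le1$, let $D(t)=(u(y+th)-u(y))/t$. Applying (6.1) at $y+th/2$ gives
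$$D(t)-D(t/2)\le C\Theta t^\alpha|h|^{1+\alpha}.$$
Let $l_y$ be the affine function tangent to $u$ at $y$. Summing over $t=2^{-j}$ gives
$$u\le l_y+C\Theta|\cdot-y|^{1+\alpha}\quad\text{in }\mathcal B.$$

Suppose $0<\varrho=|x-y|\le\rho(x)/(32M)$. For a suitable $C$, the functions
$$V_x=l_x-u+C\Theta\varrho^{1+\alpha},\qquad V_y=l_y-u+C\Theta\varrho^{1+\alpha}$$
are nonnegative in $\mathbb B_{4\varrho}(x)$. Their infima over $\mathbb B_{2\varrho}(x)$ are at most $C\Theta\varrho^{1+\alpha}$. Since $\sigma_1>0$, both are supersolutions of a uniformly elliptic operator. This operator is $\big(\delta_{ij}-u_iu_j/(1+|Du|^2)\big)\partial_{ij}$ in the curvature case, and the Laplacian in the Hessian case.

By the weak Harnack inequality [GT, Theorem 9.22], for some $p=p(n,M)>0$ their $L^p$ means over $\mathbb B_{2\varrho}(x)$ are at most $C\Theta\varrho^{1+\alpha}$. The difference $V_x-V_y=l_x-l_y$ is affine. Hence
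$$|Du(x)-Du(y)|\le C\Theta\varrho^\alpha.$$
If $|x-y|>\rho(x)/(32M)$, the estimate follows from $|Du|\le M$ and $\rho\le2U$. ∎

## 7. Proof of Theorem 3

Let $j$ be the positively $1$-homogeneous function equal to $1$ on $\Sigma$. On $\Sigma$ we have $\nabla j=\nu/\langle X,\nu\rangle$. So $1/M\le|\nabla j|\le M$ away from the origin. Put $\mathcal C=\{j\ge1\}$ and $\mathsf H=1-j$.

Outside $\mathcal C$ we have $\mathsf H\le M\operatorname{dist}(\cdot,\mathcal C)\le MR$. We also have $\mathsf H\le K_\Sigma R^2$ for some constant depending on $\Sigma$. Where $\mathsf H\ge\frac12$, this follows from the first bound. Where $\mathsf H\le\frac12$, apply Taylor's formula to a $C^2$ function with bounded Hessian that equals $j$ on $\{j\ge\frac12\}$.

Take $\Lambda=f_1/f_0$, $\alpha=1/(2\Lambda)$ and $\varpi(t)=\omega(t)/f_0+t+\eta$, with $\eta>0$. We claim that $R>\Phi(\delta_0,\mathsf H)$ outside $\mathcal C$, for suitable $K$ and $\delta_0$ depending only on $n,k,M,f_0,f_1$.

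Suppose not. As in Step 2 of Section 5, there is $\delta\in(0,\delta_0]$ such that $\Phi(\delta,\mathsf H)$ touches $R$ from below at some $P\notin\mathcal C$. Put $H=\mathsf H(P)$, $\theta=H/R\le M$, $a=a(H/\delta)$ and $q=1/(1+a)$. By (P3),
$$R+H\le C\delta\theta,\qquad\theta\le C(1-a).$$
For small $\delta_0$ we have $H<\frac12$, and $Z=P/(1-H)$ lies on $\Sigma$. By (P2), a function $G=c\,\mathsf H^q$ touches $R$ from below at $P$.

Let $\mathcal T=T_Z\Sigma$, let $A$ be the second fundamental form at $Z$, and let $v_0=-(\theta/q)Z$. At $P$,
$$
dG=\frac q\theta\,d\mathsf H,\qquad\ell=0,\qquad B=\frac{qR^2}HD^2j+a\,dG^2 .
$$
Homogeneity gives $dj(Z)=1$ and $D^2j(Z,\cdot)=0$ at $P$. So (2.3) holds. Moreover,
$$
O-P=-r_*\nu(Z),\qquad B|_{\mathcal T}=\frac{r_*}{1-H}A,\qquad\text{where }r_*=\frac{q|\nabla j|R}\theta .
$$
We have $r_*\le r\le r_*+R\le C\delta$ and $|v_0|\le2M\theta$. These facts give (T1) and (T2). Condition (T3) holds by the choice of $\Lambda$.

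Finally,
$$|X_i-Z|\le|X_i-P|+MH,\qquad r|\nu(X_i)-\nu(Z)|\le|X_i-P|+R,\qquad R/r\le2M\theta.$$
Hence $\sum t_i\big(|X_i-Z|+|\nu(X_i)-\nu(Z)|\big)\le C\theta$, and (T4) follows as in Section 5. The constant $L$ is again independent of $K$ and $\eta$. Proposition 4.1 gives a contradiction, which proves the claim.

Letting $\eta\to0$ in (P4) gives $\mathsf H\le CR^2$ wherever $0<\mathsf H\le\delta_0$. Let $X(t)$ be a unit-speed $C^2$ curve in $\Sigma$ whose initial velocity is a principal direction for $\kappa_1$. At the midpoint of $X(t)$ and $X(-t)$,
$$R\le|t|,\qquad \mathsf H\ge\frac{\kappa_1t^2}{2M}+o(t^2).$$
Therefore $\kappa_1\le C$, and (G2) completes the proof. ∎

## 8. Sharpness, and the scalar curvature equation

**Proposition 8.1.** *Let $2\le k\le n$, and let $\omega$ be a modulus that is not Dini. There are smooth strictly convex functions $u_N$ on $\mathbb B_1$ with the following properties.*

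- *They satisfy (1.1) and (1.2) with $w=\frac12$ and $M=U=1$.*
- *The functions $f_N(x)=\sigma_k(\kappa[u_N])$ have uniform positive upper and lower bounds, and a common modulus $C\omega$.*
- *We have $\rho(0)=\frac12$ and $|\kappa[u_N](0)|\ge N$.*

*Proof.* Choose a smooth path $A(t)$ of positive definite matrices with $\sigma_k(A(t))=\binom nk$. We require that $A=I$ for $t\le0$, and that $A$ be constant with norm at least $N$ for $t\ge1$. Since $k\ge2$, normalized multiples of $\operatorname{diag}(T,1,\dots,1)$ provide such a path.

Let $m$ be a mollification at unit scale of $t\mapsto\omega(e^{-t})$. Concavity of $\omega$ gives $m+|m'|+|m''|\le C\omega(e^{-t})$. Also $\int_0^\infty m=\infty$. For small $\epsilon>0$ put
$$
\zeta(x)=\epsilon\int_{\log(1/\epsilon)}^{\log(1/|x|)}m(t)\,dt,\qquad u_N(x)=\tfrac12\langle A(\zeta(x))x,x\rangle .
$$
Then $u_N=|x|^2/2$ for $|x|\ge\epsilon$. Near the origin, $u_N$ is the quadratic form with Hessian $A(1)$. In $\mathbb B_\epsilon$ we have $|Du_N|\le C_N|x|$ and
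$$D^2u_N=A(\zeta)+E,\qquad|E|+|x||DE|+|x||D\zeta|\le C_N\epsilon\,\omega(|x|).$$

The function $f_N$ differs from $\sigma_k(D^2u_N)$ by a smooth function of $(Du_N,D^2u_N)$ that vanishes to second order in $Du_N$. Also $\sigma_k(A(\zeta))$ is constant, and $\omega(t)\ge\omega(1)t$ on $[0,1]$. Hence
$$
\Big|f_N-\binom nk\Big|+|x||Df_N|\le C_N\epsilon\,\omega(|x|)\quad\text{in }\mathbb B_\epsilon .
$$
Choose $\epsilon=\epsilon(N)$ small. Then $u_N$ is strictly convex, (1.1) holds, and $f_N$ has uniform positive bounds. The left side of the last display is at most $C\omega(|x|)$ on all of $\mathbb B_1$, with $C$ independent of $N$.

Let $|y|\le|x|$. If $|x-y|\ge|x|/2$, use the bound on $f_N-\binom nk$. Otherwise use the bound on $Df_N$ and the monotonicity of $\omega(t)/t$. In both cases $|f_N(x)-f_N(y)|\le C\omega(|x-y|)$. ∎

For $k=2$ the comparison graph can be constructed. Qiu and Yan [QY] proved the purely interior estimate for constant $f$. In their Remark 1.2 they indicate an extension to smooth $f(X,\nu)$, and note that their argument does not resolve the Schauder problem. Theorem 1 supplies the curvature bound for Hölder data, and for Dini data.

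**Corollary 8.2.** *Let $n\ge3$. Let $u\in C^\infty(\mathbb B_3)$ satisfy $|u|,|Du|\le M$, $\kappa[u]\in\Gamma_2$ and $\sigma_2(\kappa[u])=f(x,u,Du)$, with $f$ as in Theorem 1. Then $|\kappa[u](0)|\le C(n,M,f_0,f_1,\omega)$.*

*Proof.* We use three known results on admissible solutions of $\sigma_2(\kappa[v])=c$, where $c>0$ is constant.

1. If $c<\binom{n-1}2\varrho^{-2}$, the Dirichlet problem on $\mathbb B_\varrho$ with smooth data has an admissible solution that is smooth up to the boundary [Iv].
2. On compact subsets, $|Dv|$ is bounded in terms of $n$, $c$, $\sup|v|$ and the distance to the boundary [Ko].
3. Let $v_1\in C^4(\mathbb B_{3/2})$ be a solution with constant $c$. Let $v_2\in C^4(\mathbb B_1)\cap C^2(\overline{\mathbb B}_1)$ be a solution with constant $c'\in(0,c)$, equal to $v_1$ on $\partial\mathbb B_1$. Then $v_2-v_1\ge1/C$ on $\mathbb B_{1/2}$, where $C$ depends only on $n,c,c'$ and $\sup|Dv_1|$ [QY, Theorem 3.1].

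Put $c=\frac12\min\{f_0,\frac18\}$. Let $v_1$ and $w$ be the solutions on $\mathbb B_2$ with boundary values $u$ and constants $c$ and $c/4$. Let $v_2$ be the solution on $\mathbb B_1$ with boundary values $v_1$ and constant $c/2$. By comparison, $u\le v_1\le w\le M$ in $\mathbb B_2$, and $v_2\le w$ in $\mathbb B_1$. By facts 2 and 3,
$$(w-u)(0)\ge(v_2-v_1)(0)\ge2\eta$$
for some $\eta=\eta(n,M,f_0)>0$.

For $x_0\in\partial\mathbb B_2$ and $t>0$, the affine function
$$x\mapsto u(x_0)+Mt+M(4-x\cdot x_0)/t$$
dominates $u$ on $\partial\mathbb B_2$. It therefore dominates $w$ in $\mathbb B_2$. Taking $x_0$ nearest to $x$ and $t=\sqrt{2-|x|}$ gives $(w-u)(x)\le CM\sqrt{2-|x|}$.

So $\Omega=\{w-\eta>u\}$ stays a controlled distance from $\partial\mathbb B_2$. By fact 2, $|Dw|\le C$ on $\Omega$. Theorem 1, applied to the pair $(u,w-\eta)$ on $\Omega$, gives the result. ∎
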